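\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\a}{\mathfrak a}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}

\title[Edge universality at finite and infinite beta]{A sharp condition for edge universality\\ at finite and infinite beta}
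\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the largest particles of the $\beta$--corners process with an arbitrary top row, allowing $\beta$ to depend on the size of the row. Under one explicit Lindeberg-type condition, their fluctuations converge to the Airy$_\infty$ line ensemble of Gorin and Kleptsyn if $\beta\to\infty$ at any rate, and to the Airy$_\beta$ line ensemble if $\beta$ has a finite positive limit. The condition is also necessary for Airy asymptotics on the natural scales. We deduce a parallel limit theorem for the Dyson Brownian Motion with arbitrary initial data, and show that Airy$_\infty$ describes the large $\beta$ fluctuations of Airy$_\beta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Take a uniformly random real, complex, or quaternion Hermitian matrix with prescribed spectrum $y=(y_1\ge\dots\ge y_N)$, and let $\chi^\ell_1\ge\dots\ge\chi^\ell_\ell$ be the eigenvalues of its $\ell\times\ell$ corner. The rows $\chi^N=y,\chi^{N-1},\dots,\chi^1$ form a Markov chain, in which $\chi^{\ell-1}$ consists of the roots of
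\begin{equation}\label{eq_chain}
 \sum_{j=1}^{\ell} g_j\prod_{i\ne j}(z-\chi_i^\ell).
\end{equation}
Here $g_j$ are independent Gamma variables of mean $1$ and variance $2/\beta$, sampled anew at each step, and $\beta=1,2,4$, respectively. For general $\beta>0$ the same rule defines the \emph{$\beta$--corners process with top row $y$}. For distinct $y_j$ it has the density \cite[(2.1)]{GK}, by the computation of Dixon and Anderson \cite{Di,An}.

As $\beta\to\infty$, the row $\chi^\ell$ freezes at the roots $x_1^\ell\ge\dots\ge x^\ell_\ell$ of the $(N-\ell)$th derivative of $P(z)=\prod_j(z-y_j)$. For distinct $y_j$ the array $\sqrt\beta(\chi_i^\ell-x_i^\ell)$ has a Gaussian limit, called the \emph{$\infty$--corners process} \cite{GM}.

Gorin and Kleptsyn \cite{GK} considered the Gaussian $\beta$ corners process, whose top row is random with density proportional to $\prod_{i<j}|y_i-y_j|^\beta\prod_j e^{-\beta y_j^2/4}$, and the Dyson Brownian Motion started from zero. They sent first $\beta\to\infty$ and then $N\to\infty$. In both models they proved finite-dimensional convergence of the fluctuations of the largest particles to the \emph{Airy$_\infty$ line ensemble}. This is the continuous centered Gaussian process with covariance
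\begin{equation}\label{eq_cov}
 \E\,\ZZ_\infty(i,t)\ZZ_\infty(j,t')=\frac{2}{\Ai'(\a_i)\Ai'(\a_j)}\int_0^\infty \Ai(\a_i+\omega)\Ai(\a_j+\omega)\,e^{-|t-t'|\omega/2}\,\frac{\d\omega}{\omega},
\end{equation}
where $\a_1>\a_2>\dots$ are the zeros of the Airy function. In their notation $\ZZ_\infty(i,t)=\ZZ(i,t/2)$.

Three questions were raised in \cite{GK}. Can the iterated limit be replaced by a joint one (Remark 1.3 there)? Does the limit persist for general top rows and initial conditions (Section 1.4 and Remark 2.19)? Can it be obtained from the edge limit at finite $\beta$ (Section 1.5)? We answer all three affirmatively, through one theorem which also covers finite $\beta$.

\subsection{Arbitrary top rows and asymptotics}
Fix a level $k$ and put $n=N-k$. We call $(y,k)$ \emph{admissible} if $n<N$ and $n$ exceeds the multiplicity of $y_1$ in $y$. The second requirement says that the largest particle has already left $y_1$ at level $k+1$. Set
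\[
 m_r(z)=\sum_{j=1}^N\frac{1}{(z-y_j)^r}.
\]
For an admissible pair the equation $m_1(z)^2/m_2(z)=n$ has a unique solution $z_c>y_1$, see Section \ref{Section_parameters}. With $m_r=m_r(z_c)$, define
\begin{equation}\label{eq_param}
 q_j=\frac{m_1}{m_2\,(z_c-y_j)},\qquad L=\Bigl(\sum_{j=1}^N q_j(1-q_j)^2\Bigr)^{1/3},\qquad E=z_c-\frac{m_1}{m_2},\qquad \sigma=\frac{L}{m_1}.
\end{equation}
The number $E$ will be the position of the edge, $\sigma$ the spacing of the particles there, and $L^2$ the number of levels in one unit of time. We let $y$ and $k$ depend on $N$, which may run through any sequence tending to infinity. Our only hypothesis is
\begin{equation}\label{eq_cond}
 \lim_{N\to\infty}\frac{q_1}{L}=0.
\end{equation}
In the spirit of Lindeberg's condition, it asks that the sum defining $L^3$ be large and that each of its terms be negligible.

For $\beta<\infty$, the \emph{Airy$_\beta$ line ensemble} $\cA^\beta_1(t)\ge\cA^\beta_2(t)\ge\dots$ is the limit of $N^{1/6}\lambda_i(tN^{-1/3})-2N^{2/3}$, where $\lambda$ is the stationary solution of $\d\lambda_i=\sum_{j\ne i}\frac{\d t}{\lambda_i-\lambda_j}-\frac12\lambda_i\,\d t+\sqrt{2/\beta}\,\d W_i$; see \cite{La,GXZ,HZ}. It is stationary and continuous. We put
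\[
 \ZZ_\beta(i,t)=\sqrt\beta\,\bigl(\cA_i^\beta(t)-\a_i\bigr).
\]
All limits of functions of $(i,t)$ below hold jointly for finitely many $i$, in the topology of uniform convergence on compact subsets of $\R$, and in distribution if the functions are random.

\begin{theorem}\label{Theorem_main}
Let $(y,k)$ be admissible, let $\beta_N\to\beta\in(0,\infty]$, and let $\chi$ be the $\beta_N$--corners process with top row $y$. Set $k(t)=k-\lfloor tL^2\rfloor$. If \eqref{eq_cond} holds, then
\begin{align}
 \lim_{N\to\infty}\Bigl(\frac{x_i^{k(t)}-E}{\sigma}+tL+\frac{t^2}{4}\Bigr)&=\a_i,\label{eq_LLN}\\
 \lim_{N\to\infty}\sqrt{\beta_N}\;\frac{\chi_i^{k(t)}-x_i^{k(t)}}{\sigma}&=\ZZ_\beta(i,t).\label{eq_CLT}
\end{align}
In particular, for $\beta<\infty$,
\begin{equation}\label{eq_ALE}
 \lim_{N\to\infty}\Bigl(\frac{\chi_i^{k(t)}-E}{\sigma}+tL+\frac{t^2}{4}\Bigr)=\cA^\beta_i(t).
\end{equation}
Conversely, each of \eqref{eq_LLN} and \eqref{eq_ALE} implies \eqref{eq_cond}.
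\end{theorem}

Our second model is the Dyson Brownian Motion $X_1\ge\dots\ge X_N$, which solves
\begin{equation}\label{eq_DBM}
 \d X_i(s)=\sum_{j\ne i}\frac{\d s}{X_i(s)-X_j(s)}+\sqrt{\frac{2}{\beta_N}}\,\d W_i(s),\qquad X(0)=y.
\end{equation}
This equation has a unique strong solution for all $\beta_N>0$ and all $y$ by \cite{CL}. Let $x_1(s)\ge\dots\ge x_N(s)$ be the roots of $\exp(-\frac s2\partial_z^2)P(z)$.

\begin{theorem}\label{Theorem_DBM}
Let $\beta_N\to\beta\in(0,\infty]$, and let $y$ and $s_*>0$ depend on $N$. Define $z_c>y_1$ by $m_2(z_c)=1/s_*$. With $m_r=m_r(z_c)$, put $E=z_c+s_*m_1$, $\sigma=s_*m_3^{1/3}$, and $s(t)=s_*+t\sigma^2$. If
\[
 \lim_{N\to\infty}\sum_{j=1}^N\Bigl(\frac{z_c-y_1}{z_c-y_j}\Bigr)^3=\infty,
\]
then
\[
 \frac{x_i(s(t))-E}{\sigma}-t\sigma m_1+\frac{t^2}{4}\to\a_i,\qquad \sqrt{\beta_N}\;\frac{X_i(s(t))-x_i(s(t))}{\sigma}\to\ZZ_\beta(i,t).
\]
\end{theorem}

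The next corollary strengthens \cite[Theorems 1.1 and 1.2]{GK} to joint and functional limits. Let $h_1^\ell>\dots>h^\ell_\ell$ be the roots of the degree $\ell$ Hermite polynomial for the weight $e^{-x^2/2}$.

\begin{corollary}\label{Cor_joint}
Let $\beta_N\to\infty$ at any rate. Let $\chi$ be the infinite Gaussian $\beta_N$ corners process and let $X$ solve \eqref{eq_DBM} with $y=0$. Put $\ell=N-\lfloor tN^{2/3}\rfloor$ and $s=1+tN^{-1/3}$. Then both
\[
 N^{1/6}\sqrt{\beta_N}\,\bigl(\chi_i^\ell-h_i^\ell\bigr)\qquad\text{and}\qquad N^{1/6}\sqrt{\beta_N}\,\bigl(X_i(s)-\sqrt s\,h_i^N\bigr)
\]
converge to $\ZZ_\infty(i,t)$.
\end{corollary}

\begin{corollary}\label{Cor_beta}
We have $\lim_{\beta\to\infty}\sqrt\beta\,(\cA_i^\beta(t)-\a_i)=\ZZ_\infty(i,t)$.
\end{corollary}

\subsection{Comparison to previous results}
For large $\beta$, the edge at a single time was studied in \cite{EPS,AHV,CLS}, and at several times in \cite{GK}. These works treat classical ensembles. Expansions of the moments of the Laplace transforms of $\cA^\beta$ in powers of $1/\beta$ appear in \cite{GZ}. We know of no earlier edge fluctuation theorem for a general top row with $\beta=\infty$ or $\beta_N\to\infty$. Theorems for fixed $\beta$ do not give one, since \eqref{eq_CLT} requires the particles to be located with an error $o(\sigma/\sqrt{\beta_N})$.

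For fixed $\beta$, Gorin, Xu, and Zhang \cite{GXZ} proved convergence of the two Gaussian models to $\cA^\beta$. Huang and Zhang \cite{HZ} characterized $\cA^\beta$ through its Stieltjes transform. The closest work is that of Huang, Xu, and Xu \cite{HXX}, who obtain $\cA^\beta$ for corners processes and the Dyson Brownian Motion with general initial data. They assume that the initial data concentrate around a limiting measure, that the observation time is macroscopic, and that the limiting density has a regular square-root edge. Theorems \ref{Theorem_main} and \ref{Theorem_DBM} need none of these assumptions. On the other hand, \cite{HXX} also treats external potentials and discrete chains, which we do not.

Tracy--Widom limits at a single time for the Dyson Brownian Motion, under various regularity assumptions on the initial data, were obtained in \cite{LY,AdH,AgH}. At $\beta=2$, an Airy process limit under conditions stated directly in terms of the initial points is proved in \cite{Ra}.

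\subsection{Universality}
The following statement contains the conjecture of \cite[Remark 2.19]{GK}, because \cite[Assumption 2.7]{GK} implies the hypotheses on $y$ in its second part.

\begin{corollary}\label{Cor_infty}
Let $\xi$ be the $\infty$--corners process whose top row $y$ has distinct coordinates. Under \eqref{eq_cond}, $\sigma^{-1}\xi_i^{k(t)}\to\ZZ_\infty(i,t)$.

Suppose that $\frac1N\sum_j\delta_{y_j}$ converges weakly to a compactly supported probability measure $\mu$, that $y_1\to B=\max\operatorname{supp}\mu$, that $\mu(\{B\})=0$, and that $\int(B-x)^{-2}\mu(\d x)=\infty$. If $k/N$ stays away from $0$ and $1$, then \eqref{eq_cond} holds, with $L\asymp N^{1/3}$ and $\sigma\asymp N^{-2/3}$.
\end{corollary}

Condition \eqref{eq_cond} also reaches both ends of the array.
\begin{enumerate}
\item Let the $y_j$ be bounded, with empirical variance bounded below, and let $k=o(N)$. Then $z_c\to\infty$ and $q_j\to1$ uniformly. Since $\sum_j(1-q_j)^2=k$, we get $L^3\sim k$. Thus \eqref{eq_cond} holds as soon as $k\to\infty$, however slowly.
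\item Let $y_j=-j$ and $n\le N/2$. Then \eqref{eq_cond} amounts to $z_c\to\infty$, while $m_1(z)\sim\log N$ for fixed $z$. Thus the Airy asymptotics hold exactly when $n/\log^2N\to\infty$.
\end{enumerate}
The converse in Theorem \ref{Theorem_main} refers to the scales \eqref{eq_param}. We do not identify the limits that arise when \eqref{eq_cond} fails, and we do not treat the space-like paths of \cite[Section 1.4]{GK}.

\subsection{Our methods}
By \eqref{eq_chain}, one step of the chain differentiates the characteristic polynomial and adds a centered noise. That the mean evolves by differentiation for every $\beta$ is known, see \cite{GM}. The recursion is linear, so the random polynomial differs from the derivative of $P$ by an exact sum of propagated noises. No deterministic error has to be compared with $\beta_N^{-1/2}$, and for this reason the rate of $\beta_N$ plays no role.

The noise has a large component which, to leading order, only multiplies the polynomial by a constant. We remove it by a random normalization. What is left has size $\beta_N^{-1/2}L/u$ at $u$ levels above $k$, provided four Taylor coefficients of the polynomial stay near their initial values. These sizes are square-summable, which in turn keeps the four coefficients in place. The case $\beta=\infty$ then follows from the martingale central limit theorem, with no local law and no orthogonal polynomials.

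For $\beta<\infty$ the same estimates give tightness. As in \cite{HXX}, we identify the limit by the characterization of \cite{HZ}. The required local law is proved by the method of characteristics, following \cite{HL,AdH,HZ}, but we apply it only to the limiting process.

\section{Parameters of the edge}\label{Section_parameters}

This section describes how the quantities \eqref{eq_param} depend on the level. For $z>y_1$ put $n(z)=m_1(z)^2/m_2(z)$, and define $q_j,L,E,\sigma$ by \eqref{eq_param} with $z$ in place of $z_c$. From $\sum q_j=\sum q_j^2=n(z)$ and $m_r'=-rm_{r+1}$ we get
\begin{gather}
 L^3=\sum_jq_j^3-n=\frac{m_1^2}{m_2^3}(m_1m_3-m_2^2)=\frac{m_1^2}{m_2^3}\sum_{i<j}\frac{(y_i-y_j)^2}{(z-y_i)^3(z-y_j)^3},\label{eq_L}\\
 \frac{\d n}{\d z}=\frac{2L^3m_2}{m_1},\qquad \frac{\d\log m_1}{\d n}=-\frac1{2L^3},\qquad \frac{\d E}{\d n}=-\frac1{m_1}.\label{eq_derivatives}
\end{gather}
Hence $n(z)$ increases strictly from the multiplicity of $y_1$ to $N$, and $z_c$ is well defined. Moreover, $q_1>1$ and $L^3\le q_1n$. Therefore \eqref{eq_cond} implies
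\begin{equation}\label{eq_weak}
 L\to\infty,\qquad n/L^2\to\infty.
\end{equation}

\begin{lemma}\label{Lemma_shift}
Assume \eqref{eq_cond}. Uniformly for bounded $t$, the pair $(y,k(t))$ is admissible for large $N$, and its parameters, marked by a tilde, satisfy
\[
 \tilde q_1\sim q_1,\quad \tilde L\sim L,\quad \tilde\sigma\sim\sigma,\quad \sigma\tilde m_1=L-\frac t2+o(1),\quad \frac{\tilde E-E}{\sigma}=-tL-\frac{t^2}4+o(1).
\]
\end{lemma}
\begin{proof}
Fix $R$ and let $z=z_c+wm_1/m_2$ with $w\in[-R/L,R/L]$. Then $z-y_j=(z_c-y_j)(1+q_jw)\sim z_c-y_j$ uniformly in $j$. So $m_r$ and $q_1$ change by factors $1+o(1)$, and so does $L$, by the last expression in \eqref{eq_L}. The first identity in \eqref{eq_derivatives} shows that $n(z)$ covers $[n-RL^2,n+RL^2]$. It remains to integrate the other two identities in turn.
\end{proof}

Thus, replacing $k$ by $k(t_0)$ preserves \eqref{eq_cond}, and shifts the time in \eqref{eq_LLN}--\eqref{eq_ALE} by $t_0$, up to vanishing changes of centering and scale. Since the limits are stationary and continuous, \emph{it is enough to prove these relations on one fixed half-line $t\le -T_1$}.

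Theorem \ref{Theorem_main} is invariant under increasing affine maps of the line. In Sections \ref{Section_innovations}--\ref{Section_converse} we therefore assume
\[
 E=0,\qquad m_1=1,\qquad\text{so that}\qquad z_c=n,\qquad \sigma=L.
\]
We write levels as $k+u$, with $u$ decreasing from $n$, and put $\kappa=2/\beta_N$.

\section{Innovations of the characteristic polynomial}\label{Section_innovations}

Here we bound the noise in \eqref{eq_chain} and show that its total effect far above level $k$ is small. We assume only \eqref{eq_weak}. The indices $u,r$ are integers in $[100L^2,n]$, and $N$ is large. We write $|f|_R=\sup_{|x|\le R}|f(x)|$, with $R\ge1$, and $\|\cdot\|_p$ for the $L^p$ norm, with $p\ge2$. Constants $C_R$ depend only on $R$. Constants in probabilistic bounds may also depend on $\sup_N\kappa$.

\subsection{Regular polynomials}
We use two rescalings of a polynomial $f$:
\[
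 \langle f\rangle_u(v)=u!\,z^{-u}f(z)\big|_{z=ue^{v/L}},\qquad [f]_u(x)=Le^{-z}f(z)\big|_{z=u+Lx}.
\]
The first serves for all $u$, and the second resolves individual roots when $u\asymp L^2$. With $\delta_u=L\log\frac u{u-1}$, the chain rule gives
\begin{equation}\label{eq_step}
 \langle f'\rangle_{u-1}(v)=\Bigl(1+\frac Lu\partial\Bigr)\langle f\rangle_u(v-\delta_u),\qquad [f']_{u-1}(x)=\Bigl(1+\frac1L\partial\Bigr)[f]_u\Bigl(x-\frac1L\Bigr).
\end{equation}
For $d=u-r\ge1$, Cauchy's formula reads
\begin{align}
 [f^{(d)}]_r(x)&=\frac{Le^{-r-Lx}\,d!}{2\pi d^d}\int_{-\pi}^\pi f(r+Lx+de^{\ii\theta})\,e^{-\ii d\theta}\,\d\theta\label{eq_Cauchy1}\\
 &=\frac{d!\,e^d}{2\pi d^d}\int_{-\pi}^\pi[f]_u\Bigl(x+\frac dL(e^{\ii\theta}-1)\Bigr)e^{d(e^{\ii\theta}-1-\ii\theta)}\,\d\theta.\label{eq_Cauchy2}
\end{align}

\begin{definition}
A real polynomial $F$ with real roots $\lambda_1\ge\lambda_2\ge\dots$ is \emph{$u$--regular} if $\lambda_1<u$ and the Taylor coefficients of $\langle F\rangle_u$ at $0$ of orders $0,1,2,3$ are within $\eps_0$ of those of $e^{v^3/3}$.
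\end{definition}

For such $F$ put $q_j=u/(u-\lambda_j)>0$. For the top row and $u=n$ this agrees with \eqref{eq_param}. The function $S=\log\langle F\rangle_u$ satisfies
\[
 LS'(0)=\sum q_j-u,\quad L^2S''(0)=\sum q_j(1-q_j),\quad L^3S'''(0)+L^2S''(0)=2\sum q_j(1-q_j)^2.
\]
We fix the absolute constant $\eps_0>0$ so small that regularity implies
\begin{equation}\label{eq_reg}
\begin{gathered}
 \tfrac12\le\langle F\rangle_u(0)\le2,\qquad \Bigl|\sum q_j-u\Bigr|\le L,\qquad \Bigl|\sum q_j(1-q_j)\Bigr|\le L^2,\\
 \sum q_j(1-q_j)^2\le2L^3,\qquad q_1\le2L.
\end{gathered}
\end{equation}
The last inequality follows from the one before it. Note also that $\sum q_j^2\le u+2L^2$. Write $z=u(1+w)$ and, for a set $J$ of indices, define the polynomial
\[
 F^J(z)=F(u)\prod_{l\notin J}(1+q_lw).
\]
In particular, $F^\varnothing=F$ and $F/(z-\lambda_j)=q_jF^{\{j\}}/u$.

\begin{lemma}\label{Lemma_bounds}
Let $F$ be $u$--regular, let $|J|\le2$, and let $f$ be $F^J$ or $LwF^J$.
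\begin{enumerate}
\item[(a)] We have $|\langle f\rangle_u|_R\le C_R$.
\item[(b)] Let $d=u-r\ge0$, $|x|\le R$, and $\rho=\sqrt{dr/u}\,|e^{\ii\theta}-1|$. Then
\[
 |f(r+Lx+de^{\ii\theta})|\le C_R\frac{u^u}{u!}\,e^{L\Re x-\rho^2/4},\qquad \bigl|[f^{(d)}]_r\bigr|_R\le C_R.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Here $1+w=e^{v/L}$, so $|w|\le2R/L$, and
\[
 \langle F^J\rangle_u(v)=\langle F\rangle_u(0)\,(1+w)^{-u}\prod_{l\notin J}(1+q_lw).
\]
If $q|w|\le\frac12$, then differentiation in $w$ verifies the identity
\begin{equation}\label{eq_log}
 \log(1+qw)=q\log(1+w)+q(1-q)\int_0^w\frac{s\,\d s}{(1+s)^2}+q(1-q)^2\int_0^w\frac{s^2\,\d s}{(1+s)^2(1+qs)}.
\end{equation}
Call $l$ exceptional if $l\in J$ or $q_l|w|>\frac12$. In the second case $q_l>L/(4R)$, so by \eqref{eq_reg} there are at most $C_R$ exceptional indices. For each of them, $|1+q_lw|$ and the first two terms on the right of \eqref{eq_log} are bounded by $C_R$, because $q_l\le2L$. Summing \eqref{eq_log} over the other indices, we bound $\log|\langle F^J\rangle_u(v)|$ by
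\[
 C_R+C\Bigl(\Bigl|\sum q_j-u\Bigr||w|+\Bigl|\sum q_j(1-q_j)\Bigr||w|^2+\sum q_j(1-q_j)^2|w|^3\Bigr).
\]
Now use \eqref{eq_reg}.

(b) Here $uw=Lx+d(e^{\ii\theta}-1)$. We have $|1+qw|\le\exp(q\Re w+q^2|w|^2/2)$, and the exponent, which equals $(|1+qw|^2-1)/2$, is at least $-\frac12$. By \eqref{eq_reg},
\[
 |F^J|\le2e\,\frac{u^u}{u!}\exp\Bigl(u\Re w+\frac u2|w|^2+L|w|+L^2|w|^2\Bigr).
\]
Further, $\Re(e^{\ii\theta}-1)=-\frac12|e^{\ii\theta}-1|^2$ and $\frac du|e^{\ii\theta}-1|\le\rho/\sqrt r\le\rho/(10L)$. These give
\[
 u\Re w+\frac u2|w|^2\le L\Re x+R^2+R\rho-\frac{\rho^2}2,\qquad L|w|\le R+\frac\rho{10},
\]
and the first bound follows. For $d=0$ it implies the second one by Stirling's formula. For $d\ge1$ we insert it into \eqref{eq_Cauchy1}, and use
\[
 Le^{-r}\frac{d!}{d^d}\frac{u^u}{u!}\le CL\sqrt{\frac du},\qquad \int_{-\pi}^\pi e^{-\rho^2/4}\,\d\theta\le C\sqrt{\frac u{dr}},\qquad \frac L{\sqrt r}\le1.\qedhere
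\]
\end{proof}

For a $u$--regular $F$ set
\[
 \pi_j=\frac{q_j}{\sum_iq_i},\qquad D_j=\frac{F}{z-\lambda_j}-\pi_jF'.
\]
Then $\sum_jD_j=0$, and $\sum_j\pi_j^2\le2/u$ by \eqref{eq_reg}. The subtraction of $\pi_jF'$ produces the cancellation on which the paper rests.

\begin{lemma}\label{Lemma_D}
For every linear functional $\Lambda$ on polynomials,
\[
 \Bigl(\sum_j|\Lambda(D_j)|^2\Bigr)^{1/2}\le\frac{3L}u\max_{|J|=2}|\Lambda(LwF^J)|.
\]
\end{lemma}
\begin{proof}
We have
\[
 D_j=\frac{q_j}u\sum_i\pi_i\bigl(F^{\{j\}}-F^{\{i\}}\bigr)=\frac{q_j}u\sum_{i\ne j}\pi_i(q_i-q_j)\,wF^{\{i,j\}}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq_reg},
\[
 \sum_jq_j^2\Bigl(\sum_i\pi_i|q_i-q_j|\Bigr)^2\le q_1\sum_{i,j}q_j\pi_i(q_i-q_j)^2\le2q_1\sum_jq_j(q_j-1)^2\le8L^4.
\]
The middle step bounds the variance of $q$ under $\pi$ by its mean square distance from $1$.
\end{proof}

\subsection{The normalized chain}
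Let $F_n$ be the multiple of $P$ with $\langle F_n\rangle_n(0)=1$. For it $S'(0)=S''(0)=0$ and $S'''(0)=2$, so it is $n$--regular. Given a $u$--regular $F_u$, with associated $\pi_j$ and $D_{u,j}$, take the variables $g_j$ used in \eqref{eq_chain} at level $k+u$ and set
\begin{equation}\label{eq_F}
 \Gamma_u=\sum_j\pi_jg_j,\quad \cM_u=\sum_j(g_j-1)D_{u,j},\quad \cE_u=\frac{\cM_u}{\max(\Gamma_u,\frac12)},\quad F_{u-1}=F_u'+\cE_u.
\end{equation}
Let $\tau$ be the largest $u\ge100L^2$ for which $F_u$ is not $u$--regular, with $\tau=0$ if there is none. For $u\le\tau$ we continue \eqref{eq_F} with $D_{u,j}=0$ and $\Gamma_u=1$.

For $u>\tau$ we have $F_{u-1}=\sum_jc_jF_u/(z-\lambda_j)$, where $c_j=1+(g_j-\Gamma_u)/\max(\Gamma_u,\frac12)>0$. Hence the roots of $F_{u-1}$ are real and interlace with those of $F_u$. If $\Gamma_u\ge\frac12$, then $c_j=g_j/\Gamma_u$, and the step agrees with \eqref{eq_chain}.

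Since $\|g_j-1\|_p\le C_p\sqrt\kappa$, Burkholder's inequality gives, for any numbers $b_j$,
\begin{equation}\label{eq_Burk}
 \Bigl\|\sum_j(g_j-1)b_j\Bigr\|_p\le C_p\Bigl(\kappa\sum_j|b_j|^2\Bigr)^{1/2}.
\end{equation}
In particular, $\|\Gamma_u-1\|_p\le C_p\sqrt{\kappa/u}$ and $\P(\Gamma_u<\frac12)\le Cu^{-2}$. Summing over $u$, we see that
\begin{equation}\label{eq_coupling}
 \text{with probability }1-O(L^{-2}),\text{ the roots of $F_u$ are $\chi^{k+u}$ for all }u>\tau.
\end{equation}

\begin{lemma}\label{Lemma_noise}
Let $\Lambda_u$ be deterministic linear functionals such that $|\Lambda_u(LwF^J)|\le K$ for all $u$--regular $F$ and $|J|=2$. For $r<r'$ put $\Theta=(L^2/r-L^2/r')^{1/2}$. Then $\|\Lambda_u(\cM_u)\|_p\le C_pK\sqrt\kappa\,L/u$, and
\[
 \Bigl\|\max_{r\le\ell<r'}\Bigl|\sum_{\ell<u\le r'}\Lambda_u(\cM_u)\Bigr|\Bigr\|_p\le C_pK\sqrt\kappa\,\Theta,\qquad \sum_{r<u\le r'}\|\Lambda_u(\cE_u-\cM_u)\|_p\le C_pK\kappa\,\Theta.
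\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{Lemma_D} and \eqref{eq_Burk}, applied conditionally on the past. The variables $\Lambda_u(\cM_u)$ are martingale differences as $u$ decreases, so the inequalities of Burkholder and Doob give the second bound. Finally, $|\Lambda_u(\cE_u-\cM_u)|\le2|\Gamma_u-1||\Lambda_u(\cM_u)|$. This has $L^p$ norm at most $C_pK\kappa Lu^{-3/2}$, and $L/\sqrt r-L/\sqrt{r'}\le\Theta$.
\end{proof}

When $\Lambda_u$ depends holomorphically on a parameter in the disc of radius $R+1$, Cauchy's formula and Minkowski's inequality give the same bounds for the supremum over the disc of radius $R$. We use this without further comment.

\begin{proposition}\label{Prop_apriori}
Put $\Phi_u=\langle F_u\rangle_u$. There is an absolute constant $T_1>100$ such that for $T\ge T_1$,
\[
 \Bigl\|\max_{u\ge\max(\tau,TL^2)}|\Phi_u-\Phi_n|_R\Bigr\|_p\le C_{p,R}T^{-1/2},\qquad \P(\tau\ge TL^2)\le C_p(\kappa/T)^{p/2}.
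\]
If \eqref{eq_cond} holds, then $\Phi_n(v)\to e^{v^3/3}$ locally uniformly in $\mathbb C$.
\end{proposition}
\begin{proof}
Let $u>\tau$. We have $\delta_u=L/u+O(L/u^2)$. By \eqref{eq_step}, Taylor's formula, and Lemma \ref{Lemma_bounds}(a),
\[
 \bigl|\Phi_{u-1}-\Phi_u-\langle\cE_u\rangle_{u-1}\bigr|_R\le C_RL^2/u^2.
\]
Since $\langle f\rangle_{u-1}(v)=e^{(v-\delta_u)/L}\langle f\rangle_u(v-\delta_u)$, Lemma \ref{Lemma_noise} applies to these functionals with $K=C_R$. Hence the maximum in the statement is at most $C_R/T+U_R$, where $\|U_R\|_p\le C_{p,R}\sqrt{\kappa/T}$. This proves the first bound.

Suppose that $\tau\ge TL^2$. By interlacing and the bound $q_1\le2L$ for $F_{\tau+1}$, the roots of $F_\tau$ do not exceed $(\tau+1)(1-\frac1{2L})<\tau$. So regularity fails because of a Taylor coefficient, and $|\Phi_\tau-\Phi_n|_1>\eps_0$. For large enough $T_1$ this forces $U_1>\eps_0/2$, and Markov's inequality gives the second bound.

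Under \eqref{eq_cond} we have $q_jw\to0$ uniformly for the top row when $w=e^{v/L}-1$ and $v$ is bounded. Summing \eqref{eq_log} yields $\log\Phi_n(v)=\frac13L^3w^3(1+o(1))\to v^3/3$.
\end{proof}

The proof also applies with $\kappa=0$, that is, with $g_j\equiv1$. Consequently, the deterministic polynomials $\bar F_u=F_n^{(n-u)}$ are $u$--regular for all $u\ge T_1L^2$.

\section{Edge limit: proof of Theorem \ref{Theorem_main} for $\beta=\infty$}\label{Section_infty}

From now until Section \ref{Section_converse} we assume \eqref{eq_cond}. We first find the limit of the deterministic polynomials, then prove tightness of the fluctuations, and then compute their law. Only the last step requires $\beta=\infty$. Put
\[
 \phi_u=[F_u]_u,\qquad \bar\phi_u=[\bar F_u]_u,\qquad \psi_u=\sqrt{\beta_N}\,(\phi_u-\bar\phi_u).
\]
The variable $s\approx u/L^2$ below corresponds to $t=-s$ in Theorem \ref{Theorem_main}.

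\subsection{Roots of the derivatives}
For $s>0$ define
\begin{equation}\label{eq_A}
 A_s(x)=\frac1{2\pi\ii}\int_{\ii\R}e^{v^3/3+sv^2/2-xv}\,\d v=e^{s^3/12+sx/2}\Ai\bigl(x+s^2/4\bigr).
\end{equation}
The second equality comes from the shift $v\mapsto v-s/2$.

\begin{proposition}\label{Prop_Airy}
If $u/L^2\to s\ge T_1$, then $\bar\phi_u\to A_s$ locally uniformly in $\mathbb C$.
\end{proposition}
\begin{proof}
Apply \eqref{eq_Cauchy1} to $F_n$ with $d=n-u$, and substitute $\ii\theta=v/L$. Write $u+Lx+de^{\ii\theta}=n(1+w)$, so that
\[
 F_n(n(1+w))=\frac{n^n}{n!}(1+w)^n\,\Phi_n\bigl(L\log(1+w)\bigr).
\]
Fix $v$ and $x$. By \eqref{eq_weak}, $Lw\to v$, so the last factor tends to $e^{v^3/3}$. Next, $n(1+w)=e^{\ii\theta}(n+\Delta)$ with $\Delta=(u+Lx)e^{-\ii\theta}-u=O(L)$. Therefore
\[
 n\log(1+w)-\ii d\theta-Lx=u(e^{-\ii\theta}-1+\ii\theta)+Lx(e^{-\ii\theta}-1)+O(L^2/n)\to\frac{sv^2}2-xv.
\]
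Finally, $e^{-u}\frac{d!}{d^d}\frac{n^n}{n!}\to1$ by Stirling's formula. Lemma \ref{Lemma_bounds}(b) supplies an integrable Gaussian majorant, so $\bar\phi_u(x)\to A_s(x)$. The same lemma gives local boundedness, hence local uniformity.
\end{proof}

The zeros of $\bar\phi_u$ are $\bar\xi_i=(x_i^{k+u}-u)/L$, and regularity makes all of them negative. By the Hurwitz theorem, $\bar\xi_i\to\a_i-s^2/4$. This is \eqref{eq_LLN} for $t\le-T_1$, and Lemma \ref{Lemma_shift} extends it to all $t$.

\subsection{Tightness}
Iterating \eqref{eq_F}, we obtain the exact formula
\begin{equation}\label{eq_Duhamel}
 \psi_r(x)=\sqrt{\beta_N}\sum_{r<u\le n}\Lambda_u^{r,x}(\cE_u),\qquad \Lambda_u^{r,x}(f)=[f^{(u-r-1)}]_{r+1}\Bigl(x-\frac1L\Bigr).
\end{equation}

\begin{proposition}\label{Prop_tight}
The processes $s\mapsto\psi_{\lceil sL^2\rceil}$, $s\ge T_1$, with values in the space of entire functions, are tight, and their limit points are continuous in $s$.
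\end{proposition}
\begin{proof}
Lemmas \ref{Lemma_bounds}(b) and \ref{Lemma_noise}, applied to \eqref{eq_Duhamel}, give $\bigl\||\psi_r|_R\bigr\|_p\le C_{p,R}$. By \eqref{eq_step},
\[
 \bigl|\psi_{u-1}-\psi_u-\sqrt{\beta_N}\,[\cE_u]_{u-1}\bigr|_R\le CL^{-2}|\psi_u|_{R+1}.
\]
Summing this and using Lemma \ref{Lemma_noise} again, we get $\bigl\||\psi_r-\psi_{r'}|_R\bigr\|_p\le C_{p,R}(|r-r'|/L^2)^{1/2}$ for $|r-r'|\le L^2$. We conclude by Montel's theorem and Kolmogorov's criterion for the linear interpolations.
\end{proof}

\subsection{The covariance}

\begin{proposition}\label{Prop_CLT}
Let $\beta_N\to\infty$. For $a$ in a finite set, let $r_a/L^2\to s_a\ge T_1$ and let $x_a$ be a zero of $A_{s_a}$. Then the variables $\psi_{r_a}(x_a)$ converge jointly to a centered Gaussian vector with covariance
\begin{equation}\label{eq_cov_psi}
 2\int_0^\infty e^{-\max(s_a,s_b)\omega}A_{s_a}(x_a+\omega)A_{s_b}(x_b+\omega)\,\frac{\d\omega}\omega.
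\end{equation}
\end{proposition}
\begin{proof}
Write $\Lambda^a_u=\Lambda_u^{r_a,x_a}$. By Lemma \ref{Lemma_noise}, replacing $\cE_u$ by $\cM_u$ in \eqref{eq_Duhamel} costs $O(\sqrt\kappa)$ in $L^2$. The resulting martingale differences have fourth moments with sum $O(\sum_uL^4/u^4)=o(1)$. Their conditional covariances are $2V_u$, where
\[
 V_u=\sum_j\Lambda_u^a(D_{u,j})\Lambda_u^b(D_{u,j}),\qquad |V_u|\le CL^2/u^2,\qquad u>\max(r_a,r_b).
\]
We claim that if $u/L^2\to s>\max(s_a,s_b)$, then in probability
\begin{equation}\label{eq_V}
 L^2V_u\to\int_0^\infty e^{-s\omega}A_{s_a}(x_a+\omega)A_{s_b}(x_b+\omega)\,\d\omega.
\end{equation}
Granting this, dominated convergence shows that $2\sum_uV_u$ tends in probability to \eqref{eq_cov_psi}, and the martingale central limit theorem finishes the proof.

To prove \eqref{eq_V}, note that $\P(u>\tau)\to1$ by Proposition \ref{Prop_apriori}, and that $\phi_u\to A_s$ in probability by Propositions \ref{Prop_Airy} and \ref{Prop_tight}. Also,
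\[
 \Lambda_u^a(F_u')=\bar\phi_{r_a}(x_a)+\sum_{u'>u}\Lambda_{u'}^a(\cE_{u'})\to A_{s_a}(x_a)=0
\]
in probability. Since $L^2\sum_j\pi_j^2\le1$, we may replace $D_{u,j}$ by $f_j=F_u/(z-\lambda_j)$ in $L^2V_u$. Partial fractions give
\[
 L^2\sum_j[f_j]_u(x)[f_j]_u(x')=K_{\phi_u}(x,x'),\qquad K_\phi(x,x')=\frac{\phi(x)\phi'(x')-\phi'(x)\phi(x')}{x-x'}.
\]
We apply \eqref{eq_Cauchy2} in each of the two variables and rescale $\theta$ by $\sqrt d$. Recall that $f_j=q_jF_u^{\{j\}}/u$, and that $L^2\sum q_j^2/u^2\le1$. So Lemma \ref{Lemma_bounds}(b) gives a deterministic Gaussian majorant for the double integral. It follows that
\[
 L^2V_u\to\E\,K_{A_s}\bigl(x_a+\ii\sqrt{s-s_a}\,\mathcal N,\ x_b+\ii\sqrt{s-s_b}\,\mathcal N'\bigr),
\]
where $\mathcal N,\mathcal N'$ are independent standard Gaussians. The classical identity $K_{\Ai}(x,x')=\int_0^\infty\Ai(x+\omega)\Ai(x'+\omega)\,\d\omega$ and the two expressions in \eqref{eq_A} yield
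\[
 K_{A_s}(x,x')=\int_0^\infty e^{-s\omega}A_s(x+\omega)A_s(x'+\omega)\,\d\omega,\qquad \E A_s(x+\ii\sqrt{s-s_a}\,\mathcal N)=A_{s_a}(x).
\]
The bound $|A_s(x)|\le Ce^{(\Im x)^2/(2s)}$, immediate from \eqref{eq_A}, allows us to exchange the expectation and the integral. This proves \eqref{eq_V}.
\end{proof}

\begin{proof}[Proof of \eqref{eq_CLT} for $\beta=\infty$]
Let $s$ range over a compact subset of $[T_1,\infty)$ and let $u=\lceil sL^2\rceil$. By \eqref{eq_coupling} and Proposition \ref{Prop_apriori}, with probability tending to $1$ the zeros of each $\phi_u$ are $\xi_i=(\chi_i^{k+u}-u)/L$ and are negative. Both $\phi_u$ and $\bar\phi_u$ converge to $A_s$ uniformly in $s$. Hence both $\xi_i$ and $\bar\xi_i$ converge to the simple zero $\a_i-s^2/4$. The mean value theorem, applied to $\bar\phi_u(\xi_i)-\bar\phi_u(\bar\xi_i)=-\beta_N^{-1/2}\psi_u(\xi_i)$, gives
\[
 \sqrt{\beta_N}\,(\xi_i-\bar\xi_i)=-\frac{\psi_u(\a_i-s^2/4)}{A_s'(\a_i-s^2/4)}+o(1)
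\]
in probability, uniformly in $s$. By Propositions \ref{Prop_tight} and \ref{Prop_CLT}, the right-hand side converges to a continuous Gaussian process. Since
\[
 \frac{A_s(\a_i-s^2/4+\omega)}{A_s'(\a_i-s^2/4)}=e^{s\omega/2}\,\frac{\Ai(\a_i+\omega)}{\Ai'(\a_i)},
\]
formula \eqref{eq_cov_psi} turns into \eqref{eq_cov}. Lemma \ref{Lemma_shift} removes the restriction $t\le-T_1$.
\end{proof}

\section{Edge limit: proof of Theorem \ref{Theorem_main} for $\beta<\infty$}\label{Section_finite}

In view of \eqref{eq_LLN}, it suffices to prove \eqref{eq_ALE}. A \emph{Nevanlinna function} is a holomorphic map from the upper half-plane $\HH$ to $\HH\cup\R$. It is \emph{particle-generated} if its representing measure is a locally finite sum of unit masses, whose locations are called poles. Such functions are extended to the lower half-plane by conjugation. We rely on the following characterization.

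\begin{theorem}[{\cite[Theorem 1.15]{HZ}}]\label{Theorem_HZ}
Let $Y_t$, $t\in\R$, be a continuous process of particle-generated Nevanlinna functions with the following two properties.
\begin{enumerate}
\item[(i)] For continuous martingales $M_t(w)$ and all $w,w'\in\mathbb C\setminus\R$,
\begin{gather*}
 \d Y_t(w)=\d M_t(w)+\Bigl(\frac{2-\beta}{2\beta}Y_t''(w)+Y_t(w)Y_t'(w)-\frac12\Bigr)\d t,\\
 \d\langle M(w),M(w')\rangle_t=\frac2\beta\,\partial_w\partial_{w'}\frac{Y_t(w)-Y_t(w')}{w-w'}\,\d t,
\end{gather*}
where the bracket extends by continuity to $w=w'$.
\item[(ii)] There are $\mathfrak d>0$, times $t_j\to-\infty$, and a tight family of random variables $C_j$, such that the poles of $Y_{t_j}$ are at most $C_j$ and
\[
 |Y_{t_j}(w)-\sqrt w|\le C_j\frac{(\Im\sqrt w)^{1-\mathfrak d}}{\Im w}\qquad\text{whenever}\quad\Im w\ge C_j\sqrt{1+\max(\Re w,0)}.
\]
\end{enumerate}
Then the poles of $Y_t$, in decreasing order, form the Airy$_\beta$ line ensemble.
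\end{theorem}

For $t\in\R$ and $u=-\lfloor tL^2\rfloor$, which may now be negative, define
\[
 \xi_j=\frac{\chi_j^{k+u}-u}L,\qquad G_u(x)=-L+\sum_j\frac1{x-\xi_j},\qquad Y^N_t(w)=-G_u\Bigl(w-\frac{t^2}4\Bigr)-\frac t2.
\]
The poles $\cA^N_j(t)=\xi_j+t^2/4$ of $Y^N_t$ differ from the left-hand side of \eqref{eq_ALE} by $O(1/L)$.

\subsection{Limit points}

\begin{proposition}\label{Prop_limit}
The processes $Y^N$ are tight, and for every interval $I$ of length $1$,
\begin{equation}\label{eq_top}
 \limsup_{N\to\infty}\P\Bigl(\sup_{t\in I}\cA_1^N(t)>R\Bigr)\le C_pR^{-p},
\end{equation}
with $C_p$ independent of $I$. Every limit point $Y$ is a continuous process of particle-generated Nevanlinna functions. It satisfies \textup{(i)} with local martingales, and for each $\zeta\in\HH$,
\begin{equation}\label{eq_entrance}
 \lim_{t\to-\infty}t\,\Bigl(Y_t\bigl((\zeta-\tfrac t2)^2\bigr)-(\zeta-\tfrac t2)\Bigr)=0\qquad\text{in probability}.
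\end{equation}
\end{proposition}
\begin{proof}
{\bf Step 1: tightness.} In terms of the parameters of level $k(t)$, Lemma \ref{Lemma_shift} gives
\[
 Y_t^N(w)=\sigma\Bigl(\tilde m_1-\sum_j\frac1{\tilde E+\sigma(w+o(1))-\chi_j^{k(t)}}\Bigr)+o(1),
\]
with deterministic errors. So a change of the base level shifts $Y^N$ in time, up to vanishing changes of variables. We may therefore move any compact time interval to a position where its right endpoint is $-T$, for any $T\ge T_1$.

By \eqref{eq_coupling} and Proposition \ref{Prop_apriori}, outside an event of probability $C_pT^{-p}+o(1)$ we have, for all $u\ge TL^2$,
\[
 G_u=\phi_u'/\phi_u,\qquad \xi_1<0,\qquad \phi_u(0)=Le^{-u}\frac{u^u}{u!}\Phi_u(0)\ge\frac{L}{6\sqrt u}.
\]
The second relation gives $\cA^N_1\le(T+1)^2/4$ on $[-T-1,-T]$, which proves \eqref{eq_top}. The processes $\phi_u$ are tight with continuous limit points, by Propositions \ref{Prop_Airy} and \ref{Prop_tight}. The map $\phi\mapsto(\phi'/\phi)|_\HH$ is continuous on nonzero entire functions with only real zeros. Since $T$ is arbitrary, $Y^N$ is tight with continuous limit points. Convergence of Nevanlinna functions implies vague convergence of their measures, so the limits are particle-generated.

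{\bf Step 2: the equation.} Put $\Xi(x)=\sum_j(g_j-1)/(x-\xi_j)$ and $G=G_u$. The logarithmic derivative of \eqref{eq_chain} gives
\[
 G_{u-1}\Bigl(x+\frac1L\Bigr)=G(x)+\frac{G'(x)+\Xi'(x)}{L+G(x)+\Xi(x)}.
\]
Work on a compact time interval and stop when $|G_u(\ii)|$ exceeds a constant. Before stopping, $G$ and $\sum_j|x-\xi_j|^{-2}$ are bounded on compact subsets of $\mathbb C\setminus\R$. By \eqref{eq_Burk}, so are all moments of $\sup|\Xi|$. Hence $|\Xi|\le L^{1/6}$ on such a set at all of the $O(L^2)$ steps, with probability tending to $1$. On this event,
\[
 G_{u-1}-G=\frac{\Xi'}L-\frac1{L^2}\Bigl(\frac12G''+\Xi''+(G+\Xi)(G'+\Xi')\Bigr)+O(L^{-5/2}).
\]
Conditionally on the past, $\Xi$ is centered, $\E\,\Xi\Xi'=-\frac\kappa2G''$, and
\[
 \E\,\Xi'(x)\Xi'(x')=\kappa\sum_j\frac1{(x-\xi_j)^2(x'-\xi_j)^2}=-\kappa\,\partial_x\partial_{x'}\frac{G(x)-G(x')}{x-x'}.
\]
The term of order $L^{-2}$ thus has conditional mean $L^{-2}(\frac{\kappa-1}2G''-GG')$, and its centered parts have total variance $O(L^{-2})$. The stopped martingale $\sum\Xi'/L$ has bounded fourth moments, so its martingale property and its bracket pass to the limit; see \cite[Chapter IX]{JS}. Therefore $\mathsf G_t(x)=-Y_t(x+t^2/4)-t/2$ is a continuous semimartingale with drift $\frac{2-\beta}{2\beta}\mathsf G''-\mathsf G\mathsf G'$ and the bracket just computed. As the fields are holomorphic, Cauchy's formula allows us to evaluate them at a smoothly moving point. Taking $x=w-t^2/4$ gives the identities in (i).

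{\bf Step 3: behavior at $-\infty$.} On the event of Step 1, with $z=ue^{v/L}=u+Lx$,
\[
 \frac{\Phi_u'(v)}{\Phi_u(v)}=x+\frac z{L^2}G_u(x).
\]
If $u/L^2\to s$, the right-hand side converges to $s(v+\mathsf G_{-s}(sv))$. By Proposition \ref{Prop_apriori}, this limit tends to $v^2$ in probability as $s\to\infty$, locally uniformly in $v\in\HH$. Substituting $v=\zeta+\zeta^2/s$, for which $sv+s^2/4=(\zeta+s/2)^2$, we get \eqref{eq_entrance}.
\end{proof}

\subsection{A local law for the limit}

\begin{proposition}\label{Prop_local}
Let $Y$ be a limit point of $Y^N$. For each $t$, the function $Y_t$ satisfies the bounds of \textup{(ii)} with $\mathfrak d=\frac12$ and a random constant $C_*$, all of whose moments are bounded uniformly in $t$.
\end{proposition}
\begin{proof}
The conclusions of Proposition \ref{Prop_limit} are invariant under time shifts, so we consider $Y_0$. Let $\cA_j(t)$ be the poles of $Y_t$ and let $R\ge5$. By \eqref{eq_top} and a union bound, the event
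\[
 \Omega_R=\{\cA_j(t)\le R+|t|\text{ for all $j$ and all }t\le0\}
\]
has probability at least $1-C_pR^{-p}$.

Fix $w$ in the domain $\mathcal D_R=\{\Im w\ge1,\ \Im\sqrt w\ge R\}$ and write $\sqrt w=a+\ii b$. For $t\le0$ set
\[
 a_t=a-\tfrac t2,\qquad w_t=(a_t+\ii b)^2,\qquad \eta_t=\Im w_t=2a_tb,\qquad Z_t=\eta_t\bigl(Y_t(w_t)-\sqrt{w_t}\bigr).
\]
Since $\dot w_t=-\sqrt{w_t}$ and $\dot\eta_t=-b$, equation (i) gives
\begin{equation}\label{eq_Z}
 \d Z_t=\Bigl(Y_t'(w_t)-\frac b{\eta_t}\Bigr)Z_t\,\d t+\frac{2-\beta}{2\beta}\,\eta_tY_t''(w_t)\,\d t+\eta_t\,(\d M_t)(w_t).
\end{equation}
Start at a time $t_0<0$, and stop when $|Z_t|\ge\sqrt b$ or some pole exceeds $R+|t|$.

Before stopping, the distance from $w_t$ to the poles is at least $\frac13a_t(a_t+b)$. Indeed, if $a_t\le2b$, it is at least $\eta_t$. If $a_t>2b$, it is at least $a_t^2-b^2-R-|t|\ge a_t^2/2$. Also, $\Im Y_t(w_t)\le b+\sqrt b/\eta_t\le2b$. By the Nevanlinna representation, both $|Y_t'(w_t)|$ and $\sum_j|w_t-\cA_j|^{-2}$ are at most $\Im Y_t(w_t)/\eta_t$. With $\gamma_t=\frac b{a_t(a_t+b)}$, we obtain
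\[
 \Re Y_t'(w_t)-\frac b{\eta_t}\le\frac{\sqrt b}{\eta_t^2},\qquad \eta_t|Y_t''(w_t)|\le12\gamma_t,\qquad \eta_t^2\sum_j|w_t-\cA_j|^{-4}\le6\gamma_t.
\]
The last expression, multiplied by $2/\beta$, is $\d\langle Z,\bar Z\rangle_t/\d t$.

Put $I=\log(1+b/a)$ and $H=I+I^2$. By It\^o's formula and \eqref{eq_Z}, the drift of $(|Z_t|^2+H)^p$ is at most
\[
 C_p\bigl(|Z_t|^2+H\bigr)^p\Bigl(\frac{\sqrt b}{\eta_t^2}+\gamma_t\bigl(H^{-1/2}+H^{-1}\bigr)\Bigr).
\]
We have $\int_{-\infty}^0\eta_t^{-2}\d t=1/(b\eta_0)$ and $\int_{-\infty}^0\gamma_t\,\d t=2I$. So the last bracket has integral at most $5$. The maximal inequality for nonnegative local supermartingales now gives
\[
 \P\bigl(\Omega_R,\ |Z_0|>\sqrt b\bigr)\le\P(|Z_{t_0}|^2>H)+C_p(H/b)^p.
\]
The first term vanishes as $t_0\to-\infty$, by \eqref{eq_entrance}. If $a\ge b$, then $H/b\le2/a$. If $a<b$, then $2ab\ge1$ gives $H/b\le C\log^2(b)/b$. In both cases $H/b\le C|w|^{-1/4}$. Since $p$ is arbitrary,
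\begin{equation}\label{eq_point}
 \P\Bigl(\Omega_R,\ |Y_0(w)-\sqrt w|>\frac{(\Im\sqrt w)^{1/2}}{\Im w}\Bigr)\le C_p|w|^{-p},\qquad w\in\mathcal D_R.
\end{equation}

Cover $\mathcal D_R$ by discs with centers $w\in\mathcal D_R$ and radii $1/|w|$, using $O(\varrho^4)$ centers of modulus at most $\varrho$. Since $|w|\ge R^2$ in $\mathcal D_R$, the sum of \eqref{eq_point} over the centers is $O(R^{-p})$ for every $p$. If the estimate holds at a center, Harnack's inequality bounds the derivatives of $Y_0$ and $\sqrt w$ in its disc by $C\Im\sqrt w/\Im w$. So the estimate holds in the whole disc, up to an absolute constant factor. Finally, the domain in (ii) with constant $4R^2$ lies in $\mathcal D_R$, as one sees by treating $a\le2b$ and $a>2b$ separately. Hence for large $R$ we may take $C_*=4R^2$ with probability at least $1-C_pR^{-p}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq_ALE}]
Proposition \ref{Prop_local} gives (ii). By the Nevanlinna representation, it also gives $\Im Y_t(w)\le C_wC_*\Im Y_t(\ii C_*)\le C_w'C_*^{3/2}$. So the brackets in (i) are integrable, and the local martingales are martingales. By Theorem \ref{Theorem_HZ}, the poles of every limit point of $Y^N$ form the Airy$_\beta$ line ensemble.

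If $Y^N\to Y$ and $t_N\to t$, then the counting measures of the poles of $Y^N_{t_N}$ converge vaguely to that of $Y_t$. By \eqref{eq_top}, no pole escapes to $+\infty$. Hence each $\cA^N_i$ converges uniformly on compact sets to the $i$th pole of $Y$.
\end{proof}

\section{Necessity of the condition: end of the proof of Theorem \ref{Theorem_main}}\label{Section_converse}

We show that a large $q_1$ produces an outlier which is still visible at level $k+TL^2$.

Assume \eqref{eq_ALE}. The levels $k(t)$ must exist for every $t$, so $n/L^2\to\infty$. If $L$ were bounded along a subsequence, then $k(t)=k$ on a fixed interval $[0,c]$. The left-hand side of \eqref{eq_ALE} would increase by at least $c^2/4$ over this interval, contradicting stationarity of the limit. Thus \eqref{eq_weak} holds, and Section \ref{Section_innovations} applies.

Suppose that the top row has $q_1\ge bL$ along a subsequence, with $0<b<1$. Then $\Phi_n$ vanishes at $L\log(1-1/q_1)\in[-2/b,0]$. By Lemma \ref{Lemma_bounds}(a), along a further subsequence $\Phi_n$ converges to an entire function. This function equals $1$ at the origin and has a zero in $[-2/b,0]$.

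Let $u=\lceil TL^2\rceil$ with $T$ large and fixed. By \eqref{eq_coupling}, Proposition \ref{Prop_apriori}, and Rouch\'e's theorem, the following holds with probability at least $\frac12$ for large $N$: the polynomial $F_u$ is $u$--regular, its roots are $\chi^{k+u}$, and $\Phi_u$ has a zero of modulus less than $3/b$. On this event
\[
 \chi_1^{k+u}\ge u-\frac{3u}{bL}.
\]
On the other hand, \eqref{eq_reg} shows that the numbers $q_j$ of $F_u$ satisfy $q_j\le1+(2/j)^{1/3}L$. For some $j$ depending only on $b$ this is at most $bL/4$, which means $\chi_j^{k+u}\le u-4u/(bL)$. Therefore
\[
 \frac{\chi_1^{k+u}-\chi_j^{k+u}}\sigma\ge\frac Tb
\]
with probability at least $\frac12$. For large $T$ this contradicts \eqref{eq_ALE}, since the law of $\cA^\beta_1(-T)-\cA_j^\beta(-T)$ does not depend on $T$. Hence \eqref{eq_cond} holds.

The same argument with $\kappa=0$ shows that \eqref{eq_LLN} implies \eqref{eq_cond}. \qed

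\section{The Dyson Brownian Motion and the corollaries}

Theorem \ref{Theorem_main} holds for every sequence satisfying \eqref{eq_cond}, so it passes to limits of corners processes by a diagonal argument. All the remaining statements follow in this way. Distances between laws below refer to any metric for our mode of convergence.

\subsection{Proof of Theorem \ref{Theorem_DBM}}
First fix $N$, $y$, $s_*$, and $\kappa=2/\beta_N$. Consider the corners process whose top row consists of $y$ and $M$ copies of $-M\eps$. Retain its $N$ largest particles, and translate them to the right by $\eps$ after each step. We claim that, as $M\to\infty$ and then $\eps\to0$, their positions after $\lfloor s/\eps^2\rfloor$ steps converge in law to $X(s)$, uniformly for bounded $s$.

As $M\to\infty$, the particles at $-M\eps$ contribute $1/\eps$ to $\sum_jg_j/(z-\lambda_j)$, by the law of large numbers. The monic polynomial $Q$ whose roots are the retained particles then evolves by
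\[
 Q^{\rm new}(z+\eps)=Q(z)\Bigl(1+\eps\sum_{j=1}^N\frac{g_j}{z-\lambda_j}\Bigr).
\]
Its increment has mean $-\frac{\eps^2}2Q''+O(\eps^3\|Q\|)$, covariance $\kappa\eps^2K_Q(z,z')+O(\eps^3\|Q\|^2)$, and fourth moment $O(\eps^4\|Q\|^4)$. Here $\|Q\|$ is the norm of the vector of coefficients. Hence the chains are tight as $\eps\to0$. Their limit points are continuous, real-rooted, and solve the martingale problem with drift $-\frac12Q''$ and covariance $\kappa K_Q$. By It\^o's formula, $\prod_j(z-X_j(s))$ solves the same problem.

This problem has a unique solution. On symmetric polynomials of the roots its generator is $\frac\kappa2\sum_i\partial_i^2+\sum_{i<j}\frac{\partial_i-\partial_j}{\lambda_i-\lambda_j}$, which lowers the degree by two. Moreover, $\sum\lambda_j^2$ is a multiple of a squared Bessel process, so the roots have Gaussian tails. Thus the generator determines all conditional moments of the symmetrized vector of roots, and these moments determine its law. The claim follows. With $g_j\equiv1$ the recursion converges to $\partial_sQ=-\frac12Q''$, so the translated roots of the derivatives converge to $x_i(s)$.

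Now take $n=\lfloor s_*/\eps^2\rfloor$, and mark the parameters \eqref{eq_param} of the enlarged row by a hat. As $M\to\infty$, we have $\hat m_1(z)\to\eps^{-1}+m_1(z)$ and $\hat m_r(z)\to m_r(z)$ for $r=2,3$. In the iterated limit $\hat z_c\to z_c$, and \eqref{eq_param} and \eqref{eq_L} give
\[
 \eps\hat L\to\sigma,\quad \hat\sigma\to\sigma,\quad \hat E+n\eps\to E,\quad \hat L-\frac{\eps\hat L^2}{\hat\sigma}\to-\sigma m_1,\quad \frac{\hat L^3}{\hat q_1^3}\to\sum_j\Bigl(\frac{z_c-y_1}{z_c-y_j}\Bigr)^3.
\]
So the expressions in \eqref{eq_LLN} and \eqref{eq_CLT} converge to those in Theorem \ref{Theorem_DBM} for $t>-s_*/\sigma^2$. This range exhausts $\R$ as $N\to\infty$, because $s_*/\sigma^2=m_2m_3^{-2/3}\ge(z_c-y_1)m_3^{1/3}\to\infty$. For each $N$, choose $\eps$ and then $M$ so that all these approximations have errors tending to $0$ as $N\to\infty$. The enlarged rows then satisfy \eqref{eq_cond}, and Theorem \ref{Theorem_main} applies. \qed

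\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{Cor_joint}]
For $X$, apply Theorem \ref{Theorem_DBM} with $y=0$ and $s_*=1$. Then $z_c=\sqrt N$, $\sigma=N^{-1/6}$, and $x_i(s)=\sqrt s\,h_i^N$.

For $\chi$, fix $N$, set $k=N$, and condition on a row $y=\chi^M$. The rows below it form the corners process with top row $y$. As $M\to\infty$, the Gaussian $\beta_N$ ensemble satisfies, in probability,
\[
 \sum_jy_j=o(M),\qquad \sum_jy_j^2\sim M^2,\qquad \max_j|y_j|=O(\sqrt M).
\]
Under these conditions \cite[Theorem 2.9]{GK} gives $x_i^\ell\to h_i^\ell$ for each fixed $\ell$. At $z=M/c$, expansion in $y_j/z$ gives $m_1\to c$, $M-m_1^2/m_2\to c^2$, and $q_j\to1$ uniformly in $j$. Thus $z_c\sim M/\sqrt N$. Since $\sum_j(1-q_j)^2=k$, we get $L^3\to N$ and $\sigma\to N^{-1/6}$.

Choose $M=M(N)$ so that, with probability at least $1-1/N$, we have $q_1\le2$, the ratios $L^3/N$ and $\sigma N^{1/6}$ are within $1/N$ of $1$, and $|x_i^\ell-h_i^\ell|\le N^{-1}\beta_N^{-1/2}$ for all $i\le\ell\le2N$. Theorem \ref{Theorem_main} applies to every sequence of such rows, hence uniformly over them. It remains to average over $y$.
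\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_beta}]
Fix a sequence $(y,k)$ satisfying \eqref{eq_cond} and let $b_\ell\to\infty$. By Theorem \ref{Theorem_main} with constant parameter $b_\ell$, we can choose increasing $N_\ell$ so that the process in \eqref{eq_CLT}, with $N=N_\ell$ and $\beta_N=b_\ell$, is within $1/\ell$ of $\ZZ_{b_\ell}$ in law. By the case $\beta=\infty$ of the same theorem, these processes converge to $\ZZ_\infty$. Hence so do the $\ZZ_{b_\ell}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_infty}]
For each $N$ choose $\beta_N\ge N$ so large that the array $\sqrt{\beta_N}(\chi-x)/\sigma$ is within $1/N$ of $\xi/\sigma$ in the Prokhorov distance for the maximum norm. Then \eqref{eq_CLT} gives the first assertion.

For the second, $m_r(z)/N\to\int(z-x)^{-r}\mu(\d x)$ locally uniformly in $z>B$. The limit of $n(z)/N$ tends to $1$ as $z\to\infty$. It tends to $0$ as $z\downarrow B$, because for each $\delta>0$
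\[
 \int\frac{\mu(\d x)}{z-x}\le\frac1\delta+\Bigl(\mu([B-\delta,B])\int\frac{\mu(\d x)}{(z-x)^2}\Bigr)^{1/2}.
\]
Hence $(y,k)$ is admissible for large $N$, and $z_c$ stays in a compact subset of $(B,\infty)$. It follows that $q_1=O(1)$ and $m_1\asymp N$. Since $\mu$ is not a point mass, \eqref{eq_L} gives $L^3\asymp N$.
\end{proof}

\end{document}
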